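\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\red}{\mathrm{red}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Exceptional mappings and isogenies]{Exceptional polynomial mappings in
any number of variables and isogenies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generalized Schur problem of Lidl and Wells asks for the polynomial mappings
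which permute $\F_p^n$ for infinitely many primes $p$. We show that there is a
constant $C(n)$ such that an indecomposable mapping of this kind either has
degree a power of an integer at most $C(n)$, or is obtained birationally from an
isogeny of a family of tori or of abelian varieties. The main step is to show
that the quotient of a variety of general type by a subgroup with small fixed
point ratios is again of general type.
\end{abstract}

\maketitle

\section*{Introduction}
A polynomial mapping in $n$ variables over a number field is called
\textit{exceptional} if it induces a permutation of $\F^n$ for infinitely many
residue fields $\F$. For $n=1$, the description of these mappings is Schur's
problem. It was solved by Fried, and its analogue for rational functions by
Guralnick, M\"uller and Saxl.

\begin{theorem}[\cite{fried},\cite{gms}]
An exceptional polynomial over $\Q$ is a composition of linear polynomials,
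power maps and Dickson polynomials. Outside finitely many degrees, an
indecomposable exceptional rational function over a number field is, over $\C$,
a quotient of an isogeny of the multiplicative group or of elliptic curves.
\end{theorem}

Lidl and Wells constructed exceptional mappings for every $n$ and conjectured
that these, together with the linear mappings, generate all others \cite{lw}.
Their examples belong to the Lie algebras $A_n$. K\"u\c{c}\"uksakall{\i}
disproved the conjecture with the mappings attached to $B_2$ and $G_2$
\cite{kuc}, and later obtained exceptional mappings from every simple Lie
algebra \cite{kuc2}. This leaves the question of what the correct statement is.
We look for it up to birational maps, since mappings such as
$(x,y)\mapsto(x,(x^2+1)y)$ are already exceptional. Accordingly, the
\textit{degree} of a mapping is the degree of the extension of function fields,
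and the mapping is \textit{indecomposable} if this extension is proper and has
no intermediate field.

We fix a definition first. Let $Z$ be a complex variety which is birationally a
torsor over a variety $S$ under a group $T$, where $T$ is a split torus or an
abelian variety over $\C(S)$. Let a finite group $G=V\rtimes G_0$ act faithfully
on $Z$ by birational maps. Suppose that $V\subset T[\ell]$ acts by translations,
for a prime $\ell$, and that $G_0$ preserves the fibration and normalizes $T$.
The isogeny $Z\to Z/V$ induces a map $Z/G_0\to Z/G$. We say that
$X\dashrightarrow Y$ is of \textit{isogeny type} if, over $\C$, it is
birationally the pullback of such a map along a dominant map
$Y\dashrightarrow Z/G$ with irreducible general fiber. For the mapping
$P^\ell_{\mathfrak g}$ of \cite{kuc}, the base $S$ is a point, $T$ is a maximal
torus and $G_0$ is the Weyl group.

In this paper, we prove that an indecomposable exceptional mapping in $n$
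variables is of isogeny type unless its degree is a power of an integer at most
$C(n)$, see Theorem~\ref{main}. Nothing is assumed about the mapping at
infinity, and rational mappings are allowed. In particular, an exceptional
mapping whose degree has no small prime factor is a composition of maps of
isogeny type. For rational mappings some exception is necessary, because of the
sporadic examples of degrees $28$ and $45$ in \cite{gms}. We do not decide
whether only finitely many degrees have to be excluded for each $n$.

For curves, one combines the Riemann--Hurwitz formula with bounds for fixed
point ratios, a method of Guralnick and Thompson \cite{gt}. Our substitute in
higher dimensions is Theorem~\ref{gentype}. It rests on the work of Hacon,
M\textsuperscript{c}Kernan and Xu \cite{hmx1,hmx2}. To treat Galois closures
which are neither uniruled nor of general type, we also use two results from
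recent preprints: the existence of good minimal models \cite{oai,hjl}, and a
theorem on singular Ricci-flat metrics \cite{fgsw}. The use of a jet determinant
on a product in Lemma~\ref{irregular} is adapted from the proofs of nonvanishing
in \cite{oai,hjl}.

The paper is organized as follows. In Section~\ref{sec:group}, we bound the
fixed point ratios of an exceptional monodromy group. In
Section~\ref{sec:fib}, we collect the curves of small degree on a variety into a
fibration. Section~\ref{sec:gt} rules out Galois closures of general type. In
Section~\ref{sec:iso}, we analyze the other Galois closures and return to the
problem of Lidl and Wells.

\section{The group associated with an exceptional mapping}\label{sec:group}
Let $\K$ be a number field. A \textit{cover} is a dominant rational map
$X\dashrightarrow Y$ between geometrically irreducible $\K$-varieties of the
same dimension. Let $\E$ be the Galois closure of $\K(X)/\K(Y)$, let $\hat G$ be
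its Galois group, and let $G$ be the normal subgroup fixing the constants of
$\E$. Both groups act transitively on the set $\Omega$ of $\K(Y)$-embeddings of
$\K(X)$ in $\E$. The cover is indecomposable if and only if $\hat G$ is
primitive. We call the cover \textit{exceptional} if some $\varphi\in\hat G$
stabilizes no $G$-orbit of ordered pairs of distinct points of $\Omega$.
Equivalently, each element of $\varphi G$ has exactly one fixed point
\cite{gms}. The first lemma is standard.

\begin{lemma}\label{tower}
An exceptional polynomial mapping is an exceptional cover. If an exceptional
cover is a composition of covers, then each of them is exceptional.
\end{lemma}
\begin{proof}
The mapping is dominant, by counting points. The $G$-orbits on pairs correspond
to the geometric components of $X\times_YX$ which dominate $Y$. If the Frobenius
element at a large prime stabilizes a component other than the diagonal, then
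the Lang--Weil estimate gives two points with the same image. This proves the
first assertion.

For the second, consider a system of blocks in $\Omega$. Each element of
$\varphi G$ fixes a block, and the average number of fixed blocks is one. So it
fixes exactly one block, and exactly one point in that block.
\end{proof}

The \textit{fixed point ratio} of a permutation is the proportion of the points
that it fixes. Recall that the minimal normal subgroups of a primitive group are
powers of a single simple group $U$, which may be abelian.

\begin{lemma}\label{fpr}
For every $\epsilon>0$ there is a constant $c$ with the following property. If
the degree of an indecomposable exceptional cover is not a power of an integer
at most $c$, then $|U|>1/\epsilon$, and every nontrivial element of $\hat G$ has
fixed point ratio at most $\epsilon$.
\end{lemma}
\begin{proof}
By the O'Nan--Scott theorem, the degree is a power of an integer at most $|U|$.
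So $|U|>c$, and we have to show that the ratios tend to zero as $|U|\to\infty$.
Note that the least index of a proper subgroup of a power of $U$ tends to
infinity.

If $\hat G$ has a regular normal subgroup which is a power of $U$, then a
nonempty set of fixed points is a coset of a proper subgroup of it, and we are
done. Otherwise $\hat G\leq G_1\wr S_t$ acts on $\Omega=\Omega_1^t$ with
$t\geq1$, where $G_1$ is primitive and is almost simple or of simple diagonal
type. Moreover the socle of $\hat G$ is its only minimal normal subgroup, so it
lies in $G$. An element which moves a coordinate has ratio at most
$1/|\Omega_1|$. It is therefore enough to consider elements of prime order in
$G_1$.

In the diagonal case, $\Omega_1=U^k/U$. An element with a fixed point is
conjugate to the product of an automorphism $a$ of $U$ and a permutation
$\sigma$ of the factors. If $\sigma=1$, it fixes $|C_U(a)|^{k-1}$ points. If
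$\sigma\neq1$ and $k\geq3$, it fixes at most $|U|^{k-2}$ points. If
$\sigma\neq1$ and $k=2$, its fixed points are the solutions of $x^a=x^{-1}$ in
$U$. By the twisted Frobenius--Schur formula their number is at most
$\sum_\chi\chi(1)$. This is $o(|U|)$, since the least degree of a nontrivial
irreducible character tends to infinity.

In the almost simple case, let $j$ be the length of the cycle of $\varphi$
through the first coordinate, and let $\varphi_1\in G_1$ be induced by
$\varphi^j$. Suppose that $\varphi_1$ stabilizes a $U$-orbit of pairs of
distinct points. Transport this orbit around the cycle and take the diagonal in
the other coordinates. We get a nondiagonal orbit of $U^t$, hence one of $G$,
stabilized by $\varphi$. So there is no such orbit, and
\cite[Theorem~1.5]{gms} applies to $G_1$. It shows that $U$ is of Lie type, and
that either $U$ has rank one or the point stabilizer is a subfield subgroup. The
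ratios tend to zero by \cite{lsaxl} when the field grows, and by \cite{lshalev},
which treats the nonsubspace actions of classical groups, when the rank grows.
\end{proof}

\section{The fibration associated with a big divisor}\label{sec:fib}
In this section and the next, varieties are complex and projective. We write
$D\preceq D'$ if $D'-D$ is pseudo-effective after pulling back to a common
model. If a nef divisor on a higher model has pushforward $\preceq D$, then it
is itself $\preceq D$, by the negativity lemma. We often use the following
consequence of \cite{mm,bdpp}.
\begin{enumerate}
\item[(MM)] If $J$ is nef on a smooth variety of dimension at most $n$ and $K+J$
is not pseudo-effective, then the variety is covered by rational curves $\gamma$
with $J\cdot\gamma\leq2n$.
\end{enumerate}

The uniform statements below are proved by considering a sequence of
counterexamples. We suppress the index and pass to subsequences freely.
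\textit{Bounded} means bounded along the sequence, and $C$ denotes a bounded
positive number which may change from line to line. A \textit{fibration} is a
dominant rational map with irreducible general fiber.

The next lemma comes from the differentiation method of Ein, K\"uchle and
Lazarsfeld \cite{ekl}; compare Hwang and Keum \cite{hk}.

\begin{lemma}\label{fib}
Let $(Y,L)$ be a sequence of normal varieties of fixed dimension with big
semiample $\Q$-divisors. Along a subsequence, there is a fibration of $Y$ whose
very general fiber $\Phi$ has the following properties.
\begin{enumerate}
\item The degree $L^{\dim\Phi}\cdot\Phi$ is bounded.
\item For each fixed $t$, eventually every curve $\gamma$ through a very general
point $x$ with $L\cdot\gamma<t\mult_x\gamma$ lies in the fiber through $x$.
\item If $\Phi=Y$, then the effective divisors $D\sim_\Q L$ have bounded
multiplicity at a very general point.
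\item If $0<\dim\Phi<\dim Y$, then for each fixed $t$, eventually $\Phi$ is a
component of the intersection of the effective divisors $D\sim_\Q L$ with
$\mult_\Phi D\geq t$.
\end{enumerate}
The fibration is preserved by all automorphisms of $(Y,L)$, including the
semilinear ones.
\end{lemma}
\begin{proof}
For a very general point $x$, let $B_x(l)$ be the intersection of the effective
divisors $D\sim_\Q L$ with $\mult_xD\geq l$. It contains the curves through $x$
with $L\cdot\gamma<l\mult_x\gamma$. Its dimension at $x$ is nondecreasing in
$l$. So we may assume that there are $s$ and $l_0$ such that this dimension is
eventually $s$ for each fixed integer $l\geq l_0$. If $s=0$, we take the points
as fibers. If $s=\dim Y$, we take $\Phi=Y$. Then no $D$ has multiplicity $l_0$
or more at $x$, and a count of conditions gives $L^s\leq l_0^s$.

Otherwise fix $l\geq l_0$, and let $\Phi$ be an $s$-dimensional component of
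$B_x(l)$ through $x$. It is also a component of $B_x(2l)$. By
\cite[Proposition~2.3]{ekl}, in the form of \cite[Lemmas~5.3 and~5.4]{hjl},
\[ \mult_\Phi D\geq\mult_xD-l \ \text{ for all effective } D\sim_\Q L,
\qquad L^s\cdot\Phi\leq2^{\dim Y}l^s. \]
For a very general $y\in\Phi$, the first inequality gives
$B_y(l)\subset B_x(2l)$. Near $y$ the right side is $\Phi$, and the left side
has dimension $s$. Hence $\Phi$ is the only component of $B_y(l)$ through $y$.
It follows that the varieties $\Phi$ are the fibers of a fibration, and that
they do not depend on $l$. The four properties follow, and the invariance is
clear from the construction.
\end{proof}

\section{The covers associated with varieties of general type}\label{sec:gt}
Consider a sequence of varieties $Z$ of general type and dimension $n\geq2$,
with finite groups $G$ acting faithfully by birational maps. We want to show
that the poles of the pluricanonical forms on $Z/G$ can be confined to divisors
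whose normal bundles are not too negative.

We use smooth models of $Z/G$ on which the branch divisor has simple normal
crossings. Let $e_B$ be the ramification index of $Z$ over a prime divisor $B$.
Then $K+\sum(1-1/e_B)B$ is big. By \cite[Theorem~1.3 and Lemma~7.3]{hmx2}, for
$n$-dimensional log canonical pairs with $K+\Delta$ big and coefficients in a
fixed set with the descending chain condition, there are a uniform $\beta<1$
with $K+\beta\Delta$ big and a uniform multiple of $K+\Delta$ which is
birational. So there are fixed integers $e_0$ and $m_0$, with $e_0!\mid m_0$,
such that on each of our models $|m_0(K+\Delta)|$ is birational, where
\[ \Delta=\sum_B\Bigl(1-\frac1{\min(e_B,e_0)}\Bigr)B. \]

Start with one model and blow up strata until the positive part of the crepant
pullback of $\Delta$ has disjoint components \cite[Proposition~2.36]{km}. Call
the result $Y$. Let $\Gamma$ be the coefficientwise minimum of this positive
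part and the divisor $\Delta$ of $Y$, and put
\[ \alpha=K_Y+\Gamma. \]
The pair $(Y,\Gamma)$ is terminal and $m_0\Gamma$ is integral. On $Y$ and on
all higher models, the multiples of $K+\Delta$ have the same sections as those
of $\alpha$. By \cite{hmx2} again, there is a fixed $0<\delta\leq1/e_0$ such
that $K+\Delta-\delta\Delta_\red$ and $\alpha-\delta\Gamma_\red$ are big.

Put $b=\lceil4n/\delta\rceil$. Fix $k\geq(n+1)m_0$ so large that
\begin{equation}\label{eq:k}
(k+2)\rho\leq R/2,\quad\text{where}\quad R=\binom{n+k}{n},\quad
\rho=(b+2)(k+1)^{n-2}.
\end{equation}

We say that a rational function has \textit{bounded level} if it is a ratio of
two sections of a divisor $\preceq C\alpha$ on $Y$. This property is preserved
by a bounded number of field operations. Since $K_Y\preceq\alpha$, it also holds
for a ratio of two forms $dg_1\wedge\dots\wedge dg_n$ built from functions of
bounded level.

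\begin{lemma}\label{jets}
There are a bounded multiple $M$ of $m_0$ and a sum $\Gamma_0$ of some of the
terms of $\Gamma$ such that the following hold.
\begin{enumerate}
\item A bounded number of functions of bounded level define a birational map
which contracts no component of $\Gamma_0$.
\item The divisor $L=(M+2)K_Y+M\Gamma_0+\Gamma_\red$ separates $k$-jets at a
general point.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose general sections $s_0,\dots,s_{n+1}$ of $m_0\alpha$. Put $x_i=s_i/s_0$
for $1\leq i\leq n+1$ and $x_{n+2}=s_0/(dx_1\wedge\dots\wedge dx_n)^{m_0}$.
These functions have bounded level and map $Y$ birationally into $\PP^{n+2}$.
Let $H$ be the hyperplane class, and let $\pi:Y\dashrightarrow S$ be the
fibration given by Lemma~\ref{fib} for $H$. Its fibers $\Phi$ have some
dimension $r$ and bounded degree, so we may assume that they lie in a fixed
Hilbert scheme. Let $A$ be the pullback to $S$ of the Pl\"ucker class of this
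scheme. We take $S$ smooth with $A$ free; the map defined by $A$ is birational.
By flattening, we may resolve $\pi$ by a smooth model $Y^\dagger$ on which every
divisor with image of codimension at least two in $S$ is exceptional over $Y$.

\textit{Step 1.} If $r<n$, then the Seshadri constant of $A$ at a very general
point tends to infinity. Otherwise Lemma~\ref{fib} and hyperplane sections give
a curve of bounded degree through a very general point of $S$. The fibers over
it sweep out a variety of bounded degree in $\PP^{n+2}$. A general curve section
of this variety has bounded degree and lies in no fiber, contrary to
Lemma~\ref{fib}(2). By (MM), it follows that
\begin{equation}\label{eq:base}
-K_S\preceq\eta A\quad\text{eventually, for each fixed }\eta>0.
\end{equation}

\textit{Step 2.} We show that $\pi^*A\preceq C\alpha$. Choose $y_1,\dots,y_r$
among the $x_i$ which are algebraically independent over $\C(S)$, and let
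$\partial_1,\dots,\partial_r$ be the dual derivations over $\C(S)$. The form
$\omega=dy_1\wedge\dots\wedge dy_r$ gives a section of
$K_{Y^\dagger/S}+(r+1)H$. So if $g$ is a ratio of sections of $D$, then
$\partial_ig$ is a ratio of sections of $K_{Y^\dagger/S}+(r+1)H+2D$. The linear
relations over $\C(S)$ among the monomials of bounded degree in the $x_i$ form
the kernel of the matrix of their derivatives of bounded order. Hence the ratios
of the Pl\"ucker coordinates are ratios of minors of this matrix, and
\[ \pi^*A\preceq C\bigl(K_{Y^\dagger}-\pi^*K_S+(r+2)H\bigr). \]
Apply \eqref{eq:base} with $C\eta\leq1/2$ and push forward to $Y$.

\textit{Step 3.} Let $\Gamma_0$ be the sum of the terms of $\Gamma$ which
dominate $S$ and along which the form $s_0$ has a pole. Choose a transcendence
basis $t_1,\dots,t_{n-r}$ of $\C(S)$ among the ratios of the Pl\"ucker
coordinates, and write
\[ s_0=\psi\cdot(\omega\wedge dt_1\wedge\dots\wedge dt_{n-r})^{m_0}. \]
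By Step~2, the function $\psi$ has bounded level, and the $\partial_i$ preserve
bounded level. Each $x_i$ has a minimal equation of bounded degree over
$\C(S)[y_1,\dots,y_r]$. Differentiating these equations, we see that $\psi$ has
bounded degree on $\Phi$. The argument with minors now shows that the Hilbert
point of the image of $\Phi$ under $(x,\psi)$ has coordinates of bounded level.
Thus functions of bounded level map $Y$ birationally into a fixed family
$\mathcal U\to\mathcal M$, fiber onto fiber, and $\psi\omega^{m_0}$ is a fixed
relative form on $\mathcal U$.

Replace $\mathcal M$ by a minimal closed subset which contains the image of $S$
for infinitely many terms of the sequence. Then any fixed dense open subset of
$\mathcal M$ eventually meets this image. On every model of $\Phi$ the poles of
$\psi\omega^{m_0}$ have order less than $m_0$. So there is a fixed projective
model $\mathcal U'$ of $\mathcal U$ whose general fiber is smooth, and on which
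the divisor of this form has simple normal crossings and disjoint polar
components. Any divisorial valuation of a fiber along which the form has a pole
is then a divisor on that fiber. The map $Y\dashrightarrow\mathcal U'$ gives
(1).

\textit{Step 4.} Since $s_0$ is general, all the $s_i$ restrict to sections of
$m_0(K_\Phi+\Gamma_0)$ on a general fiber in $Y^\dagger$, where $\Gamma_0$ also
denotes the strict transform. The sheaf
$\pi_*\mathcal O(m_0(K_{Y^\dagger/S}+\Gamma_0))$ is weakly positive
\cite[Theorem~1.1]{fujino}. That is, suitable reflexive symmetric powers of it
are generically generated after an arbitrarily small ample twist. Take the
moving part of the resulting linear system and use \eqref{eq:base}. For each
fixed $\eta>0$, we eventually get a nef $\Q$-divisor
\[ J\preceq K_Y+\Gamma_0+2\eta\,\pi^*A \]
whose restriction to $\Phi$ has Seshadri constant at least $1/m_0$ at a general
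point. Fix $c>0$ with $2c\,\pi^*A\preceq\alpha$. Take $M=(n+k+2)m_0$ and
$\eta=c/2M$. Then
\[ MJ+c\,\pi^*A\preceq M(K_Y+\Gamma_0)+\alpha\preceq L-K_Y. \]
At a very general point, the Seshadri constant of the left side is eventually
larger than $n+k+1$. Indeed, $MJ$ takes care of the curves in a fiber, and
Step~1 of all other curves. Nadel vanishing gives (2).
\end{proof}

From now on, let $H$ be the sum of the moving part of $|L|$ and the hyperplane
class of the map in Lemma~\ref{jets}(1). Then $H\preceq C\alpha$. On a higher
model, $H$ is free and defines a birational morphism $\mu$ onto a normal variety
$\bar Y$. Run the $(K+\Delta)$-minimal model program over $\bar Y$ \cite{bchm}.
On the resulting $\Q$-factorial model $Y'$, put
\[ P=K_{Y'}+\Delta+(2n+1)H. \]
By the cone theorem, $P-H$ is nef. Since $P$ is nef and $P\preceq C(K+\Delta)$,
and since $K+\Delta$ has the same sections as $\alpha$, we obtain the first of
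the inequalities
\begin{equation}\label{eq:P}
P\preceq C\alpha,\qquad \delta\sum_{B\subset\Delta}P^{n-1}\cdot B\leq P^n.
\end{equation}
The second holds because $P-\delta\Delta_\red$ is big.

A component $B$ of $\Gamma$ is of the \textit{first kind} if it survives on $Y'$
and $K+4nP$ is pseudo-effective on a resolution of $B$. Otherwise it is of the
\textit{second kind}. Write $\Gamma=\Gamma_1+\Gamma_2$ accordingly. By (MM), a
surviving component of the second kind is covered by rational curves with
\begin{equation}\label{eq:short}
P\cdot\gamma\leq1/2,\quad\text{and hence}\quad H\cdot\gamma=0.
\end{equation}
So $\mu$ contracts every component of $\Gamma_2$. In particular,
$\Gamma_0\leq\Gamma_1$.

\begin{lemma}\label{second}
A component $B$ of the second kind is covered by curves $\gamma$, contracted by
$\mu$, with the following property. Let $z$ be a local equation of $B$ at a
general point of $\gamma$. As $\psi$ runs over the holomorphic germs on $\bar Y$
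at $\mu(\gamma)$ which vanish on $\mu(B)$, the functions $(\psi/z)|_\gamma$ span
a space of dimension at most $b+1$.
\end{lemma}
\begin{proof}
Let $1-a$ be the coefficient of $B$ in $\Delta$, so that $a\geq\delta$. On any
step of the program containing $B$, adjunction to the normalization $\bar B$
reads
\begin{equation}\label{eq:adj}
(K+\Delta+aB)|_{\bar B}=K_{\bar B}+\Diff,\qquad \Diff\geq0,
\end{equation}
and the functions $\psi/z$ are sections of $-B$ along the fibers over $\bar Y$.

Suppose that some step contracts $B$, and let $\Psi\subset\bar B$ be a general
fiber of this contraction. Both $-B$ and $-(K+\Delta)$ are ample on $\Psi$, so
$-\delta B\preceq-K_\Psi$. Apply bend and break \cite{mm} to a general complete
intersection curve in $\Psi$. It gives covering curves with
$-B\cdot\gamma\leq2n/\delta$, as required.

Suppose that $B$ survives, and let $\Psi$ be a component of a general fiber of
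$\bar B\to\mu(B)$. We may assume that some $\psi/z$ is nonzero on $\Psi$. Let
$Q$ be the moving part of the system of these sections, free on a resolution
$\tilde\Psi$. Its pushforward is $\preceq-B$. If
$K_{\tilde\Psi}+P+\frac\delta2Q$ were pseudo-effective, then \eqref{eq:adj}
would give
\[ \delta Q\preceq-aB\preceq P-K_\Psi\preceq2P+\tfrac\delta2Q
\quad\text{on }\Psi. \]
Then $\frac\delta2Q\preceq2P$, also on $\tilde\Psi$, and $K_{\tilde\Psi}+3P$
would be pseudo-effective. But the rational curves \eqref{eq:short} cover
$\tilde\Psi$, so they satisfy $(K_{\tilde\Psi}+3P)\cdot\gamma\leq-2+3/2$. Hence
(MM) applies to $P+\frac\delta2Q$, and gives covering curves with
$Q\cdot\gamma\leq4n/\delta$.
\end{proof}

Now we show that the components of the second kind can be discarded.

\begin{lemma}\label{discard}
We have $\alpha\preceq C(K_Y+\Gamma_1)$.
\end{lemma}
\begin{proof}
Choose $R$ sections of $L$ which separate $k$-jets at a general point. The
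determinant of their $k$-jets is a nonzero section of
$R\bigl(L+\frac k{n+1}K_Y\bigr)$. We claim that it vanishes to order at least
$3R/2$ along each component $B$ of $\Gamma_2$.

Near a general point of $B$ the sections are, up to a common regular factor,
functions $\psi_1,\dots,\psi_R$ pulled back from $\bar Y$. Choose local
coordinates $(z,u,w)$ as follows: $z=0$ defines $B$, the functions $u$ come from
$\bar Y$ and are coordinates on $\mu(B)$, and the $w_1$-lines in $B$ are curves
from Lemma~\ref{second}. Expand $\psi_i=\sum_pz^p\psi_{i,p}(u,w)$. Then
$\psi_{i,0}$ depends only on $u$, and Lemma~\ref{second} applies to
$\psi_i-\psi_{i,0}$. Hence the vector $(\psi_{i,1})_i$ satisfies a linear
differential equation in $w_1$ of order at most $b+1$. Let $\partial^{\nu'}$
denote a derivative in $(u,w)$ of order at most $k$. It follows that the
matrices $(\partial^{\nu'}\psi_{i,0})$ and $(\partial^{\nu'}\psi_{i,1})$ have
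ranks at most $(k+1)^{n-2}$ and $(b+1)(k+1)^{n-2}$.

Index the rows of the determinant by $\nu=(\nu_1,\nu')$ with $|\nu|\leq k$.
Replacing $\partial_z$ by $z\partial_z$ and expanding by columns, we get
\[ z^{\sum_\nu\nu_1}\det(\partial_z^{\nu_1}\partial^{\nu'}\psi_i)
=\sum_{p_1,\dots,p_R}z^{\sum p_i}
\det\bigl(p_i^{\nu_1}\partial^{\nu'}\psi_{i,p_i}\bigr). \]
Consider a nonzero term. At most $\rho$ of the $p_i$ are $0$ or $1$. Let $N_j$
be the number of rows with $\nu_1<j$. On a set of $j$ integers, every polynomial
agrees with one of degree less than $j$. So at most $N_j$ of the $p_i$ lie in
$\{2,\dots,j+1\}$. Therefore
\[ \sum_ip_i=\sum_{q\geq1}\#\{i:p_i\geq q\}
\geq(R-\rho)+\sum_{j=0}^k(R-\rho-N_j)=2R+\sum_\nu\nu_1-(k+2)\rho, \]
and the claim follows from \eqref{eq:k}.

Put $M'=M+2+k/(n+1)$. The claim gives
\[ \tfrac12(\Gamma_2)_\red\preceq M'K_Y+M\Gamma_0+(\Gamma_1)_\red
\preceq M'(K_Y+\Gamma_1), \]
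because $\Gamma_0\leq\Gamma_1$, $(\Gamma_1)_\red\leq m_0\Gamma_1$ and
$M+m_0\leq M'$. Thus $\alpha\preceq(1+2M')(K_Y+\Gamma_1)$.
\end{proof}

Let $B$ be of the first kind. At the generic points of the codimension two
subvarieties of $Y'$ contained in $B$, take the minimal resolution of $Y'$. Then
blow up as little as possible so that the strict transform $B^\sharp$ is smooth
and has normal crossings with the rest of $\Delta$ and the exceptional divisors.
Outside codimension three in $Y'$, this identifies $B^\sharp$ with $\bar B$. So
the normal bundle of $B^\sharp$ defines a divisor class $\mathcal N$ on
$\bar B$.

\begin{lemma}\label{normal}
For all $B$ of the first kind, $-\mathcal N\preceq CP$ on $\bar B$, where $C$
depends only on $n$.
\end{lemma}
\begin{proof}
We have $\mathcal N=B|_{\bar B}-\Lambda$ with $\Lambda\geq0$. With $a$ as in
\eqref{eq:adj}, we first show that $a\Lambda\leq5\Diff$. This is a computation
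on a transversal surface, along one branch $\beta$ of $B$. Let $\lambda$ and $d$
be the coefficients of $\Lambda$ and $\Diff$. If $\lambda\neq0$, then the final
transform of $\beta$ meets an exceptional curve. If $a'$ is the log discrepancy
of this curve for $\Delta$, then $d=1-a'+a\lambda$.

Let $\Theta\geq0$ be the crepant pullback of $\Delta+aB$ to the minimal
resolution. An exceptional curve with self-intersection $-s$ which meets $B$ has
coefficient at least $1-1/s\geq1/2$ in $\Theta$, as we see by intersecting it
with $K+\Theta$. The nonexceptional components also have coefficients at least
$1/2$. Let $m_i$ and $\mu_i$ be the multiplicities of the strict transforms of
$\beta$ and $\Theta$ at the successive points blown up on $\beta$. Then
\[ d\geq\sum_im_i(\mu_i-1),\qquad a'\leq1+\sum_im_i. \]
The points with $\mu_i\geq3/2$ come first, and the sum of their $m_i$ is at most
$2d$. After them, $\beta$ is smooth and meets no other branch of the strict
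transform of $\Theta$. Its intersection number with the new exceptional curves
is at most $2d$, and this bounds the number of remaining blowups. So
$a'\leq1+4d$ and $a\lambda\leq5d$.

Since $B$ is of the first kind, \eqref{eq:adj} gives
$\Diff\preceq(4n+1)P+aB|_{\bar B}$. Since $P-\delta B$ is big, we can write
$P\sim_\Q xB+D$ with $x\geq\delta$ and $D\geq0$ not containing $B$. Hence
$B|_{\bar B}\preceq P/\delta$, and
\[ -\mathcal N\preceq\tfrac5a(4n+1)P+4B|_{\bar B}
\preceq\tfrac{20n+9}\delta P.\qedhere \]
\end{proof}

We are ready to prove the main result of this section.

\begin{theorem}\label{gentype}
For every $n$ there is $\epsilon(n)>0$ with the following property. Let a finite
group $G$ act faithfully on an $n$-dimensional variety $Z$ of general type by
birational maps, and let $G_0$ be a subgroup. If every nontrivial element of $G$
has fixed point ratio at most $\epsilon(n)$ on $G/G_0$, then $Z/G_0$ is of
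general type.
\end{theorem}
\begin{proof}
For $n=1$ this follows from the Riemann--Hurwitz formula and the Hurwitz bound.
For $n\geq2$, take a sequence of counterexamples whose largest ratio $\epsilon$
tends to zero. Put $X=Z/G_0$ and $N=[G:G_0]$. By \eqref{eq:P} and
Lemma~\ref{discard}, there is a fixed rational $\eta>0$ such that
$K_Y+\Gamma_1-\eta P$ is big.

Call a prime divisor $E$ of $X$ \textit{bad} if it lies over a component $B$ of
$\Gamma_1$ with ramification index $e_E<\min(e_B,e_0)$. Let $g$ generate an
inertia group over $B$. The sheets belonging to bad divisors are fixed by a
nontrivial power $g^e$ with $e<e_0$. Hence, for each $B$,
\begin{equation}\label{eq:sparse}
\sum_{E\text{ bad over }B}\deg(E/B)\leq e_0\epsilon N.
\end{equation}

For large divisible $m$, we look for a section of $mP$ on the normalization of
$Y'$ in $\C(X)$ which vanishes to order at least $m/\eta$ along every bad $E$.
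The space of all sections has dimension asymptotic to $NP^nm^n/n!$. Along
$B^\sharp$ the cover is locally a quotient of a Kummer cover, so the pullback of
$B^\sharp$ equals $e_EE$ near $E$. The leading coefficient of a section of order
$j$ along $E$ is therefore a section of the pullback of
$mP-(j/e_E)\mathcal N$ to $E$. By Lemma~\ref{normal}, for $j<m/\eta$ these
coefficients lie in a space of dimension at most
\[ \deg(E/B)\,(1+C/\eta)^{n-1}(P^{n-1}\cdot B)\frac{m^{n-1}}{(n-1)!}
+o(m^{n-1}), \]
uniformly in $j$. Sum over $j$ and $E$, and use \eqref{eq:sparse} and
\eqref{eq:P}. We have to impose at most $C\epsilon NP^nm^n+o(m^n)$ conditions.
So the required section $s$ exists once $\epsilon$ is small.

Put $m'=m/\eta$. The product of $s$ with a section of $m'(K_Y+\Gamma_1-\eta P)$
is a rational $m'$-canonical form on $X$. Consider a divisorial valuation of
$\C(X)$ with ramification index $e$ over $\C(Y)$, and let $a$ be the log
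discrepancy of its restriction for $(Y,\Gamma_1)$. Apart from the contribution
of $s$, the form has order at least $m'(ea-1)$. We have $a\geq1$, except on the
components $B$ of $\Gamma_1$, where $a\geq1/\min(e_B,e_0)$. So this order can be
negative only along the bad divisors, and there $s$ contributes at least $m'$.
All these forms are thus regular on a smooth model of $X$. Their ratios generate
a field of transcendence degree $n$, so $X$ is of general type. This is a
contradiction.
\end{proof}

\section{The covers associated with tori and abelian varieties}\label{sec:iso}
We return to the notation of Section~\ref{sec:group}. Consider a sequence of
indecomposable exceptional covers $X\dashrightarrow Y$ of dimension $n$, where
the degree of the $i$-th cover is not a power of an integer at most $i$. Suppose
that over $\C$ the variety $X$ dominates no variety of general type of positive
dimension. We will show that these covers are of isogeny type along a
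subsequence.

A \textit{stable fibration} is a $\hat G$-stable subfield of $\E$ which is
algebraically closed in $\E$. Among those on which $\hat G$ acts faithfully,
choose one of least transcendence degree, and let $Z$ be a model of it. Our
cover is geometrically the pullback of $Z/G_0\to Z/G$ along a fibration, where
$G_0$ is a point stabilizer in $G$. So we replace $\E$ by this subfield. Then
every stable fibration with fibers of positive dimension has the following
property: some minimal normal subgroup $V$ of $\hat G$ lies in $G$, acts
trivially on the base, and acts faithfully on the generic fiber.

By Lemma~\ref{fpr}, the group $V$ is a power of a simple group $U$ with
$|U|\to\infty$, and the fixed point ratios tend to zero. Since $X$ dominates
$Z/G_0$, Theorem~\ref{gentype} shows that $Z$ is eventually not of general type.
Note that if $V$ is abelian, then it is regular on $\Omega$ and
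$G=V\rtimes G_0$.

\begin{lemma}\label{toric}
If $Z$ is uniruled, then the cover is eventually of isogeny type, with $T$ a
torus.
\end{lemma}
\begin{proof}
We begin as in Prokhorov and Shramov \cite{ps}. The $\hat G$-equivariant minimal
model program over $\K$ \cite{bchm,pro} gives a stable fibration over a base $S$
whose generic fiber $\Phi$ is a terminal Fano variety. These varieties are
bounded \cite{birkar}. So a fixed multiple of $-K_\Phi$ embeds $\Phi$ in
$\PP^d$, with ideal generated in degrees at most $e$, where $d$ and $e\geq1$ are
bounded. By Jordan's theorem, $V$ is abelian. Let $\ell=|U|$.

Diagonalize $V$ over $\C(S)$, with characters $\chi_0,\dots,\chi_d$. Let $T'$ be
the subgroup of the diagonal torus defined by the relations
$\prod\chi_i^{a_i}=1$ with $\sum|a_i|\leq2e$ which hold on $V$. It acts by
scalars on the eigenspaces of $V$, so it does not depend on the basis and is
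normalized by $G$. Monomials of degree at most $e$ with the same character for
$V$ have the same character for $T'$. Hence $T'$ preserves $\Phi$. There are
only finitely many possible sets of relations, so $T'$ has a bounded number of
components, and $V$ lies in its identity component for large $\ell$. Let $T$ be
the image of this component in the automorphism group of $\Phi$. A faithful
action of a torus is generically free, so $Z$ is birationally a $T$-torsor over
its quotient by $T$.
\end{proof}

Suppose from now on that $Z$ is not uniruled. We use the following two results.
\begin{enumerate}
\item[(a)] A complex projective variety which is not uniruled has a minimal
model with semiample canonical class \cite{oai}, \cite[Theorem~1.1]{hjl}.
\item[(b)] Let $W$ be a projective klt variety of dimension $d$ with
$K_W\sim_\Q0$, with the Ricci-flat metric of \cite{egz} in an ample class. The
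completion of the universal cover of $W_\reg$ is an $\mathrm{RCD}(0,2d)$ space
\cite[Theorem~6.1]{fgsw}.
\end{enumerate}
From (b) we need only a consequence of the Bishop--Gromov inequality: every ball
in $W_\reg$ is covered by a bounded number of balls of one tenth the radius.

By (a), the Iitaka fibration of $Z$ exists. It is stable, and its fibers have
positive dimension and Kodaira dimension zero. Among the stable fibrations with
these two properties, choose one with the least fiber dimension $d$, and let $V$
be as above. Take an ample divisor $L_0$ on a smooth equivariant model of the
generic fiber, invariant under $\hat G$. Let $W$ be the ample model of $K+tL_0$
on the geometric generic fiber, for small $t>0$. By (a), it has canonical
singularities and $K_W\sim_\Q0$. We regard it as a complex variety. The group
$V$ acts on $W$, and $L_0$ gives an ample $\Q$-divisor $L$ on $F=W/V$. We also
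write $L$ for its pullback to $W$.

The lifts of the elements of $\hat G$ act semilinearly on $W$, normalize $V$ and
preserve $L$. A fibration of $W$ invariant under these lifts descends to a
stable fibration. By the choice of $d$, we have:
\begin{enumerate}
\item[($*$)] An invariant fibration of $W$ whose fibers have positive dimension
and Kodaira dimension zero is constant.
\end{enumerate}

\begin{lemma}\label{abelian}
The group $V$ is eventually abelian.
\end{lemma}
\begin{proof}
Otherwise the nonabelian simple group $U$ acts faithfully on $W_\reg$. It
preserves the Ricci-flat metric in the class of $L$, by uniqueness. Take a point
$x$ whose orbit has diameter $D>0$. By (b), the set of $g\in U$ with
$\operatorname{dist}(gx,x)\leq D/5$ has density bounded below. The least degree
of a nontrivial representation of $U$ tends to infinity. So every element of $U$
is eventually a product of three elements of this set, by the theorem of Gowers
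and Nikolov--Pyber \cite{gowers,np}. This gives $D\leq3D/5$, a contradiction.
\end{proof}

\begin{lemma}\label{sub}
Let $\mathcal W$ be $W$, or $W\times W$ with the diagonal action. Let $\Phi$ be
the fiber given by Lemma~\ref{fib} for $\mathcal W/V$, polarized by $L$ or by
$L\boxtimes L$. If $\dim\Phi>0$, then $\mathcal W$ has an invariant fibration
whose fibers have positive dimension and Kodaira dimension zero, and map into
the fibers $\Phi$.
\end{lemma}
\begin{proof}
Let $\Psi$ be a component of the preimage of $\Phi$. It moves in a covering
family, so $\kappa(\Psi)\geq0$. It is enough to show that $\Psi$ is not of
general type, since we can then take the relative Iitaka fibration. This is
clear if $\Psi=\mathcal W$.

Otherwise put $s=\dim\Psi$, and write $L$ for the polarization. By
Lemma~\ref{fib}(4), for each fixed $t$ the variety $\Psi$ is eventually a log
canonical center, at its generic point, of an effective divisor equivalent to
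$cL$ with $c\leq2n/t$. Subadjunction gives
$K_\Psi\cdot L^{s-1}\leq(2n/t)\,L^s\cdot\Psi$ on a resolution of $\Psi$; see the
proof of \cite[Proposition~5.5]{hjl}. The map $\Psi\to\Phi$ is Galois, of some
degree $v$, so $L^s\cdot\Psi\leq Cv$. If $\Psi$ is of general type, then
$v\leq C\vol(K_\Psi)$ by \cite[Theorem~1.1]{hmx1}. For large $t$ these bounds
contradict the Khovanskii--Teissier inequality
\[ K_\Psi\cdot L^{s-1}\geq\vol(K_\Psi)^{1/s}(L^s\cdot\Psi)^{(s-1)/s}.\qedhere \]
\end{proof}

\begin{lemma}\label{irregular}
The variety $W$ is eventually birational to an abelian variety.
\end{lemma}
\begin{proof}
The Albanese map of $W$ is a fibration \cite{kawamata}, and its fibers have
Kodaira dimension zero \cite{cp}. By ($*$), it is birational or constant.
Suppose that it is constant, so that $d\geq2$. Rescale $L$ so that its Seshadri
constant at a very general point of $F$ lies between $1$ and $2$.

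\textit{Step 1.} By Lemma~\ref{fib}(2), the fiber $\Phi$ for $(F,L)$ has
positive dimension. By Lemma~\ref{sub} and ($*$), we get $\Phi=F$. Thus
$L^d\cdot F$ is bounded, and so are the multiplicities of the effective divisors
$D\sim_\Q L$ at a very general point of $F$.

\textit{Step 2.} We show that the fiber $\Phi$ for $F_2=(W\times W)/V$ is a
point. Otherwise consider the fibration of $W\times W$ given by Lemma~\ref{sub}.
On a terminal minimal model, let $D$ be the strict transform of a general very
ample divisor of its base. For small $t$, the multiples of $K+tD\sim_\Q tD$ have
the same sections as on a resolution of the fibration. Since the fibers have
Kodaira dimension zero, our fibration is the Iitaka fibration of $D$.

Since $W$ has trivial Albanese variety, $D$ is linearly equivalent to a sum of
divisors from the two factors. So the fibration is a product of two invariant
fibrations of $W$, whose fibers have Kodaira dimension zero. By ($*$), one of
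them is constant. Hence $\Phi$ is the preimage of a subvariety $\Phi'\subset F$
under one of the projections $F_2\to F$. It follows that the degree of $\Phi$ is
at least $(L^d\cdot W)(L^{\dim\Phi'}\cdot\Phi')\geq|V|$, which is unbounded.
This contradicts Lemma~\ref{fib}(1). Therefore the Seshadri constant of
$L\boxtimes L$ at a very general point of $F_2$ tends to infinity.

\textit{Step 3.} Let $\ell=|U|$. A divisor fixed by a nontrivial element of $V$
would give a klt pair on $F$ with trivial log canonical class and with a
coefficient $1-1/\ell$. This is impossible for large $\ell$
\cite[Theorem~1.5]{hmx2}. So $W\to F$ is \'etale over $F_\reg$, and the
cotangent sheaf of $F$ is semistable of degree zero \cite{miyaoka}. Its
restriction to a general complete intersection curve $\gamma$ of divisors in
$|aL|$ is semistable for large $a$ \cite{flenner}, and so are its symmetric
powers. Filter the sections by their order along $\gamma$. On $\gamma$, a
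semistable bundle has no sections if its degree is negative, and otherwise has
$h^0$ at most the sum of its degree and its rank. For large divisible $m$, and
for all $j$, we get
\begin{equation}\label{eq:sym}
\frac{h^0(F_\reg,\Sym^j\Omega^1\otimes2mL)}{\operatorname{rank}\Sym^j\Omega^1}
\leq\Bigl(\frac{2m}a+1\Bigr)^{d-1}\bigl(2m\,a^{d-1}L^d\cdot F+1\bigr)\leq Cm^d.
\end{equation}

\textit{Step 4.} Fix a large integer $k$. By Step~2, the space
$\mathcal V=H^0(F_2,m(L\boxtimes L))$ eventually separates $km$-jets at a
general point, for large divisible $m$. Put $R=\binom{km+2d}{2d}$. Since $V$ is
abelian, $V\times V$ acts on $\mathcal V$, and we can choose $R$ eigenvectors
which separate these jets. Their jet determinant on $W_\reg\times W_\reg$ is
again an eigenvector. As $K_W\sim_\Q0$, its divisor comes from an effective
divisor $D\sim_\Q Rm(L\boxtimes L)$ on $F\times F$.

Filter $\mathcal V$ by the order of vanishing along the diagonal of $W\times W$.
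The $j$-th graded piece embeds in the space of sections in \eqref{eq:sym}. So
the sections of order greater than $4km$ have codimension at most $Ck^dm^{2d}$.
This is less than $R/2$ if $k$ was chosen large enough. After a change of basis,
at least half of our $R$ sections have order greater than $4km$. Their
derivatives of order at most $km$ have order greater than $3km$. Hence $D$ has
multiplicity at least $Rkm$ along the diagonal. Restrict $D/Rm$ to
$F\times\{y\}$ for a very general $y$. We get an effective divisor equivalent to
$L$ with multiplicity at least $k$ at $y$. For large $k$, this contradicts
Step~1.
\end{proof}

We collect these results and obtain the main theorem.

\begin{theorem}\label{main}
For every $n$ there is a constant $C(n)$ with the following property. Let
$X\dashrightarrow Y$ be an indecomposable exceptional cover of $n$-dimensional
varieties over a number field. Suppose that over $\C$ the variety $X$ dominates
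no variety of general type of positive dimension; for example, $X$ may be
unirational. If the degree is not a power of an integer at most $C(n)$, then the
cover is of isogeny type. In particular, its degree is $\ell^r$ with $\ell$
prime and $r\leq2n$.
\end{theorem}
\begin{proof}
Otherwise there is a sequence as at the beginning of this section in which no
cover is of isogeny type. By Lemma~\ref{toric}, we may assume that $Z$ is not
uniruled. By Lemma~\ref{irregular}, the generic fiber of a stable fibration is
birational to a torsor under an abelian variety $T$ of dimension $d\leq n$. This
structure is canonical, so $G$ normalizes $T$. By Lemma~\ref{abelian}, the group
$V$ is an elementary abelian $\ell$-group with $\ell\to\infty$. For
$\ell>2d+1$, the group $\mathrm{GL}_{2d}(\Z)$ has no element of order $\ell$, so
$V$ acts by translations. The cover is then of isogeny type, a contradiction.
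Finally, the degree is $|V|$ and $V\subset T[\ell]$.
\end{proof}

Now we return to the problem of Lidl and Wells. Given an exceptional polynomial
mapping, refine its extension of function fields to a tower of extensions
without intermediate fields. The varieties in the tower are unirational, and
each step is exceptional by Lemma~\ref{tower}. Theorem~\ref{main} gives the
following.

\begin{corollary}
An exceptional polynomial mapping in $n$ variables is a composition of rational
maps, each of which is birational, or of isogeny type, or of degree a power of
an integer between $2$ and $C(n)$. If its degree has no prime factor at most
$C(n)$, then the last case does not occur.
\end{corollary}

\begin{remark}
Suppose that $S$ is a point, $T$ is a torus and $G_0$ acts by group
automorphisms. By a theorem of Farkas \cite{farkas}, the quotient $T/G_0$ is an
affine space exactly when the character lattice of $T$ is the weight lattice of
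a root system with Weyl group $G_0$. This is the place of the mappings
$P^\ell_{\mathfrak g}$ of \cite{kuc,kuc2} among the maps of isogeny type.
\end{remark}

\end{document}
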